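\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\ord}{ord}
\def\C{{\mathbb C}}
\def\T{{\mathcal T}}
\def\Q{{\mathcal Q}}

\begin{document}

\title{Volumes of Dehn fillings along slopes at distance at least three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a finite volume hyperbolic $3$-manifold and let $\alpha,\beta$ be slopes on one of its cusps, neither a boundary slope. We prove that if $\Delta(\alpha,\beta)\geq 3$, then one of $M(\alpha)$, $M(\beta)$ has simplicial volume at least $\vol(M)-C$, where $C$ is an absolute constant. The slopes may be short, and the fillings may be Haken or non-hyperbolic. Hence, boundary slopes aside, at most four fillings of a cusp lose more than $C$ in volume. The inequality is false at distance $1$. It follows that hyperbolic knot manifolds with two non-Haken small Seifert fillings at distance at least $3$ have bounded volume, and that at distance at least $4$ all but finitely many of them are fillings of four explicit manifolds. The proof is a maximum principle for the volume function on a curve of characters.
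\end{abstract}

\maketitle

\section{Introduction}

A basic principle of Dehn surgery is that two fillings of a hyperbolic $3$-manifold cannot both be degenerate if their slopes are far apart. Gordon's conjectures on exceptional slopes \cite{Go2} are precise forms of it. Boyer, Gordon and Zhang \cite{BGZ1} showed, for instance, that a small Seifert slope lies within distance $5$ of the boundary slope of an essential once-punctured torus, and they classified the examples at distances $4$ and $5$; see also \cite{BGZ2}. In this paper we prove a form of the principle which applies to hyperbolic and non-hyperbolic fillings alike, and which takes effect at distance $3$.

Throughout, $M$ is a compact, connected, oriented $3$-manifold whose interior has a complete hyperbolic metric of finite volume, and $T$ is a torus in $\partial M$. If $\partial M=T$ we call $M$ a \emph{hyperbolic knot manifold}. A slope on $T$ is a \emph{boundary slope} if it is the slope of an orientable essential surface whose boundary is non-empty and contained in $T$. There are only finitely many of these \cite{Ha}. For a compact oriented $3$-manifold $Y$ with empty or toral boundary we put
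$$\vol(Y)=v_3\|Y,\partial Y\|,$$
where $\|\cdot\|$ is simplicial volume and $v_3$ is the volume of the regular ideal tetrahedron. This is the usual volume if $Y$ is hyperbolic, it vanishes if $Y$ is Seifert fibred, and it does not increase under Dehn filling \cite[Chapter 6]{Th}.

\begin{thm}\label{main}
There is an absolute constant $C$ with the following property. If $\alpha,\beta$ are slopes on $T$ which are not boundary slopes and $\Delta(\alpha,\beta)\geq 3$, then
$$\vol(M)-C\ \leq\ \max\{\vol(M(\alpha)),\vol(M(\beta))\}\ \leq\ \vol(M).$$
\end{thm}

The content of the theorem is the lower bound. The earlier lower bounds known to us concern long slopes. Neumann and Zagier \cite{NZ} found the asymptotic loss of volume for a fixed $M$. Futer, Kalfagianni and Purcell \cite{FKP} bounded the ratio $\vol(M(\alpha))/\vol(M)$ for slopes of length greater than $2\pi$. The closest result is due to Hodgson and Kerckhoff \cite{HK}, who bounded the loss by $0.198$ for slopes of normalised length greater than $7.5832$. This gives the conclusion of Theorem \ref{main} when $\Delta(\alpha,\beta)\geq 58$. For recent work on additive bounds see \cite{Vi}. These results all come from deforming or modifying the metric, which cannot be expected to work for the short slopes covered by Theorem \ref{main}.

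\begin{cor}\label{four}
Apart from boundary slopes, at most four slopes $\alpha$ on $T$ satisfy $\vol(M(\alpha))<\vol(M)-C$.
\end{cor}

The hypothesis on boundary slopes is automatic in several cases of interest.

\begin{thm}\label{nonhaken}
$(1)$ Let $M$ be a hyperbolic knot manifold. If $M(\alpha)$ and $M(\beta)$ are irreducible and non-Haken and $\Delta(\alpha,\beta)\geq 3$, then one of them has volume at least $\vol(M)-C$.

$(2)$ Let $M_K$ be the exterior of a hyperbolic knot in $S^3$ and let $p/q$ be a slope with $|q|\geq 3$. Suppose that $M_K(p/q)$ is irreducible and non-Haken, or that $M_K$ contains no closed essential surface and $p/q$ is not a boundary slope. Then $\vol(M_K(p/q))\geq\vol(M_K)-C$.
\end{thm}

Next we turn to exceptional fillings. The distance between two exceptional slopes is at most $8$ \cite{LM}, and only finitely many hyperbolic knot manifolds have two at distance greater than $5$ \cite{Ag}. Pairs of toroidal slopes at distance at least $4$ are classified in \cite{Go1} and \cite{GW3}. The following result treats pairs of small Seifert slopes, where neither filling supplies an essential surface. By a \emph{small Seifert} manifold we mean one which fibres over $S^2$ with at most three exceptional fibres. Let $M_1,M_2,M_3,M_{14}$ be the four two-cusped manifolds of \cite{GW3}. The first three are the exteriors of the Whitehead link, the $10/3$ two-bridge link and the Whitehead sister link.

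\begin{thm}\label{seifert}
Consider the hyperbolic knot manifolds $M$ having slopes $\alpha,\beta$ such that $M(\alpha)$ and $M(\beta)$ are small Seifert with finite first homology.

$(1)$ If $\Delta(\alpha,\beta)\geq 3$ then $\vol(M)\leq C$.

$(2)$ All but finitely many of those with $\Delta(\alpha,\beta)\geq 4$ are Dehn fillings of $M_1$, $M_2$, $M_3$ or $M_{14}$.
\end{thm}

Theorem \ref{main} fails at distance $1$. Baker \cite{Ba} found Berge knots of arbitrarily large volume whose exteriors contain no closed essential surface. Their two cyclic slopes give fillings of volume zero, and are not boundary slopes by \cite[Theorem 2.0.3]{CGLS}. We do not know whether the theorem holds at distance $2$, or for boundary slopes. The constant $C$ is effective, but we have not computed it, and the theorem does not settle Gordon's conjectures.

The proof takes place on a curve $E$ of representations through the holonomy of $M$. The volume of a representation, studied by Hodgson, Dunfield \cite{Du} and Francaviglia \cite{Fr}, is a function $V$ on $E$ with maximum $\vol(M)$. We look for a point of $E$ at which $\alpha$ or $\beta$ is killed and $V$ is almost maximal. Such points are detected by the poles of $H=f_\delta^2/(f_\alpha f_\beta)$, where the $f_\gamma$ are the trace functions of \cite{CGLS}. When $\Delta(\alpha,\beta)\geq 3$ the class $\delta$ can be chosen so that $H$ decays exponentially at infinity. From $H$ we build a function $q\geq 0$ which vanishes exactly at the poles. We then show that, for an absolute constant $k$, a bounded correction of $V-kq$ takes its maximum where $q=0$.

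That maximum may occur at an ideal point of $E$. There we use the action on a tree. The surgery argument in \S\ref{trees} is adapted from the proof of \cite[Proposition 1.6.1]{CGLS}, and the cocycle used there is modelled on the barycentre construction of \cite{BB+}.

Background material is in \S\ref{background}. In \S\ref{trees} we bound $V$ at the points where a slope is killed. The function $q$ is constructed in \S\ref{beginning} and the maximum principle is proved in \S\ref{end}. The remaining results are deduced in \S\ref{applications}.

\section{Background results for the proof of Theorem \ref{main}}\label{background}

We write $L=\pi_1(T)=H_1(T)$ and represent slopes by primitive elements of $L$. Let $\ell(\gamma)$ be the length of $\gamma\in L$ on a horospherical torus rescaled to have area $1$. Then $\ell(\gamma)\ell(\gamma')\geq|\gamma\cdot\gamma'|$.

\subsection{Long slopes}

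\begin{prop}[Hodgson--Kerckhoff]\label{long}
If $\ell(\alpha)>7.5832$ then $\vol(M(\alpha))\geq \vol(M)-0.198$.
\end{prop}

For knot manifolds this is \cite[Theorem 1.3]{HK}. In general, apply that theorem with very long slopes on the other boundary tori, and note that the resulting manifold is a filling of $M(\alpha)$.

\subsection{Bounded cocycles}

Let $Y$ be a compact, connected, oriented $3$-manifold with universal cover $\widetilde Y$, and let $\pi_1(Y)$ act on a set $\Q$. By a \emph{bounded cocycle} we mean an invariant alternating function $c:\Q^4\to[-v_3,v_3]$ satisfying the cocycle identity. The basic example is the signed volume $\Vol$ of the ideal tetrahedron spanned by four points of $\mathbb P^1(\C)$. It equals $D(z)$, where $z$ is the cross-ratio and $D$ is the Bloch--Wigner dilogarithm, and it vanishes if two of the points coincide.

A \emph{marking} is an equivariant function $\widetilde Y\to\Q$, not required to be continuous, which is constant on each component of $\partial\widetilde Y$. Applying $c$ to the marks of the vertices of a lifted singular simplex gives a relative cocycle on $(Y,\partial Y)$. Let $c(Y)$ be its value on the fundamental class.

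\begin{lemma}\label{cocycle}
The number $c(Y)$ does not depend on the marking, and $|c(Y)|\leq\vol(Y)$.
\end{lemma}

\begin{proof}
The inequality is immediate from the definition of simplicial volume. Two markings are related by the usual prism homotopy. It vanishes on simplices in $\partial Y$, because the prism over such a simplex carries only two marks.
\end{proof}

Thus $c(Y)$ can be computed as a sum over the tetrahedra of a triangulation, from the marks of the vertices alone. The cocycle descends to the space obtained by collapsing each boundary component to a point, so an ideal triangulation serves equally well.

\subsection{A curve of representations}

The following facts are standard; see \cite[Chapter 5]{Th}, \cite{CS} and \cite{NZ}. Near the holonomy character of $M$, the characters for which the cusps other than $T$ remain parabolic form a curve. Passing to a finite extension of its function field, we obtain a compact connected Riemann surface $E$ with function field $K$, a point $p_0\in E$, and a representation $\rho:\pi_1(M)\to SL_2(K)$ such that:
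\begin{itemize}
\item $\rho$ specialises at $p_0$ to a lift of the holonomy of $M$;
\item the peripheral subgroups of the tori other than $T$ have parabolic image;
\item $\rho(L)$ is diagonalisable over $K$.
\end{itemize}
Fix an eigenline of $\rho(L)$ and let $\xi_\gamma\in K^*$ be the square of the eigenvalue of $\rho(\gamma)$ on it, for $\gamma\in L$. The function $\xi_\gamma$ is non-constant if $\gamma\neq0$, and $\xi_\gamma(p_0)=1$. Put
$$f_\gamma=\xi_\gamma-2+\xi_\gamma^{-1},\qquad u_\gamma=\log\xi_\gamma=x_\gamma+i\theta_\gamma .$$
Ratios of the logarithms vanishing at $p_0$ tend to the corresponding ratios of translations in the cusp. Hence
\begin{equation}\label{shape}
|(f_\gamma/f_{\gamma'})(p_0)|=\ell(\gamma)^2/\ell(\gamma')^2 .
\end{equation}
We call $p\in E$ \emph{bounded} if $\xi_\gamma(p)\in\C^*$ for all $\gamma\in L$. The unbounded points form a non-empty finite set.

Each component of $\partial\widetilde M$ determines a point of $\mathbb P^1(K)$, equivariantly: we take the chosen eigenline for $T$ and the unique fixed point for the other tori. Subdivide the Epstein--Penner decomposition \cite{EP} into an ideal triangulation, inserting flat tetrahedra if necessary. The four vertices of the $j$-th tetrahedron have a cross-ratio $z_j\in K\setminus\{0,1\}$, whose value at $p_0$ is the shape of that tetrahedron in the complete structure. Define
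$$V(p)=\sum_j D(z_j(p)).$$
Since $D$ is continuous on $\mathbb P^1(\C)$, with $D(0)=D(1)=D(\infty)=0$, the function $V$ is continuous on all of $E$. Clearly $V(p_0)=\vol(M)$. Lemma \ref{cocycle}, applied to $\Vol$ at generic points of $E$, gives
\begin{equation}\label{vmax}
V\leq \vol(M).
\end{equation}
For a basis $\mu,\lambda$ of $L$ we have $dV=\pm\frac12(x_\mu\,d\theta_\lambda-x_\lambda\,d\theta_\mu)$; see \cite{NZ}, \cite[\S4.5]{CCGLS} and \cite{Du}. The other cusps contribute nothing because they remain parabolic. So for distinct slopes $\alpha,\beta$,
\begin{equation}\label{dV}
dV=\kappa\,(x_\alpha\,d\theta_\beta-x_\beta\,d\theta_\alpha),\qquad \kappa=\pm\frac1{2\Delta(\alpha,\beta)} .
\end{equation}
In particular $V$ is real analytic near every bounded point.

\section{The volume at a point where a slope is killed}\label{trees}

For a bounded point $p$ and $0\neq\gamma\in L$, let $n_p(\gamma)=\ord_p(\xi_\gamma-1)\geq0$. In this section we prove the following.

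\begin{prop}\label{killed}
Let $\alpha$ be a slope on $T$ which is not a boundary slope, and let $p\in E$.

$(1)$ If $\xi_\alpha(p)\in\C^*$ then $p$ is bounded.

$(2)$ If $p$ is bounded and $n_p(\alpha)>n_p(\delta)$ for some non-zero $\delta\in L$, then $V(p)\leq\vol(M(\alpha))$.
\end{prop}

Part (1) is due to Culler and Shalen. We include it because it comes out of the same argument. The point of (2) is that $\rho$ need not have a limit at $p$.

\subsection{A cocycle on a tree}

Suppose that a group acts on a tree $\T$. Suppose also that each vertex $w$ carries a complex projective line $P_w$, and that each edge at $w$ is assigned a point of $P_w$, all equivariantly. Let $\Q$ be the disjoint union of the edges of $\T$, the ends of $\T$ and the lines $P_w$. Define $\pi_w:\Q\to P_w$ as follows. It is the identity on $P_w$. Any other $y\in\Q$ is sent to the point assigned to the first edge on the way from $w$ to $y$, where $P_{w'}$ is regarded as located at $w'$ and an edge at its midpoint. Put
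$$c_\T(y_0,\dots,y_3)=\sum_w\Vol(\pi_wy_0,\dots,\pi_wy_3).$$

\begin{lemma}\label{treecocycle}
At most one term of this sum is non-zero, and $c_\T$ is a bounded cocycle.
\end{lemma}

\begin{proof}
Suppose that the term at $w$ is non-zero and let $w'\neq w$. At most one $y_i$ lies in the direction of $w'$ as seen from $w$. The other three lie in the direction of $w$ as seen from $w'$, so the term at $w'$ vanishes. Each term satisfies the cocycle identity, and hence so does the sum.
\end{proof}

From now on $\T$ is the tree of $SL_2$ over the completion of $K$ at $p$ \cite{Se}. The group $\pi_1(M)$ acts on it through $\rho$, without inversions. The set $P_v$ of edges at a vertex $v$ is a complex projective line, and the points of $\mathbb P^1(K)$ are ends of $\T$. Four distinct such ends with cross-ratio $z$ leave some vertex in four different directions if and only if $z(p)\notin\{0,1,\infty\}$. In that case the four directions have cross-ratio $z(p)$. Therefore
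\begin{equation}\label{Vtree}
V(p)=c_\T(M).
\end{equation}

The group $L$ preserves the line $\mathcal A\subset\T$ joining its two eigenlines, and $\gamma\in L$ translates $\mathcal A$ by $|\ord_p\xi_\gamma|$. If $\xi_\gamma(p)\in\C^*$ and $\gamma\neq0$, then $\gamma$ fixes precisely the vertices within distance $\ord_p(\xi_\gamma-1)$ of $\mathcal A$. The peripheral subgroups of the other tori are parabolic and finitely generated, so each of them fixes a vertex.

\subsection{Labelled surfaces}

Let $S\subset M$ be a compact, two-sided, properly embedded surface whose boundary consists of curves of slope $\alpha$ on $T$. We allow $S$ or $\partial S$ to be empty. Let $\widetilde S$ be its preimage in $\widetilde M$, and call the components of $\widetilde M\setminus\widetilde S$ \emph{regions}. We say that $S$ is \emph{labelled} if the regions are equivariantly labelled by vertices of $\T$, so that the two regions adjacent to any component of $\widetilde S$ are labelled by the two endpoints of an edge. That edge is the label of the component. The \emph{complexity} of $S$ is the sum of the squares of the genera of its components.

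If $\xi_\alpha(p)\in\C^*$, a labelled surface exists. Indeed, map the components of $\partial\widetilde M$ over $T$ affinely and equivariantly to $\mathcal A$ and its translates, and map the other components equivariantly to fixed vertices. Extend equivariantly over $\widetilde M$, and take the transverse preimage of the midpoints of the edges.

Labelled surfaces can be modified as follows. Let $P\subset M$ be a connected planar surface which meets $S$ in exactly one boundary curve $\partial_0P$, and whose other boundary curves, if any, have slope $\alpha$ on $T$. Let $\widetilde P$ be a component of its preimage. It lies in a region with some label $v$, and it meets a component of $\widetilde S$ with some label $e=[v,v']$. Assume that
\begin{equation}\label{star}
\text{the stabiliser of $\widetilde P$ fixes $e$.}
\end{equation}
Then every component of $\widetilde S$ which meets $\widetilde P$ has label $e$. Replace an annular neighbourhood of $\partial_0P$ in $S$ by two parallel copies of $P$. The result is again labelled: give the product neighbourhood of $\widetilde P$ the label $v'$, and extend equivariantly. We call this \emph{surgery along $P$}. Condition \eqref{star} always holds when $P$ is a disc.

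\begin{lemma}\label{closed}
For every labelled surface there is a closed labelled surface of no greater complexity.
\end{lemma}

\begin{proof}
Surger along compressing discs until the surface is incompressible. This does not raise the complexity. Since $\alpha$ is not a boundary slope, each component with boundary is now a boundary parallel annulus. Such an annulus cuts off a solid torus. Discard the annulus and all components inside the solid torus, and give each component of the preimage of the solid torus the label of the adjacent region outside it. Repeat until no boundary remains.
\end{proof}

\begin{proof}[Proof of Proposition \ref{killed}(1)]
By Lemma \ref{closed} there is a closed labelled surface. The component of $\partial\widetilde M$ stabilised by $L$ lies in a single region, whose label is fixed by $L$. So no element of $L$ translates $\mathcal A$, and $p$ is bounded.
\end{proof}

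Now assume the hypotheses of part (2), and put $Y=M(\alpha)$. A vertex fixed by $L$ lies within distance $n_p(\delta)$ of $\mathcal A$. Since $n_p(\alpha)\geq n_p(\delta)+1$,
\begin{equation}\label{link}
\text{$\alpha$ fixes every edge at every vertex fixed by $L$.}
\end{equation}

\begin{lemma}\label{incompressible}
A closed labelled surface $S$ of least complexity has no compressing disc in $Y$.
\end{lemma}

\begin{proof}
Otherwise there is a compressing disc whose interior misses $S$ and which meets the filling solid torus in meridian discs. Let $P$ be its intersection with $M$, and let $\widetilde P$ and $v$ be as above. The group $\pi_1(P)$ is generated by loops around the boundary curves on $T$. So the stabiliser of $\widetilde P$ is generated by conjugates $g\alpha g^{-1}$ for which $gLg^{-1}$ stabilises a boundary plane in the region containing $\widetilde P$. Each such $gLg^{-1}$ fixes $v$. By \eqref{link} the stabiliser of $\widetilde P$ fixes every edge at $v$, so \eqref{star} holds.

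Surger $S$ along $P$. When its boundary is capped off, the new surface is homeomorphic to $S$ compressed along an essential curve, so it has smaller complexity. Lemma \ref{closed} now contradicts the choice of $S$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{killed}(2)]
Take $S$ as in Lemma \ref{incompressible}. Let $M_i$ be the pieces of $M$ cut along $S$, and $Y_i$ the corresponding pieces of $Y$. A region over $M_i$ with label $v$ gives an action of $\pi_1(M_i)$ on $P_v$, and so a flat $\mathbb P^1$-bundle over $M_i$. This bundle has a flat section over each component of $\partial M_i$. Over a copy of a component of $S$, use its label. Over a torus of $\partial M$, use the edge at $v$ which points to the end of $\T$ chosen for that torus in \S\ref{background}. By \eqref{link}, the bundle over the piece containing $T$ has trivial holonomy along $\alpha$. So that bundle, and its section over $T$, extend over the filling solid torus.

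Let $\T'$ be the tree dual to the preimage of $S$ in $\widetilde Y$. Each $Y_i$ is $\pi_1$-injective in $Y$ by Lemma \ref{incompressible}. Hence the bundle is trivial over the piece of $\widetilde Y$ corresponding to a vertex $w$ of $\T'$, and its flat sections there form a projective line $P_w$. The sections over $S$ assign a point of $P_w$ to each edge at $w$. Lemma \ref{treecocycle} gives a bounded cocycle $c_{\T'}$ for $\pi_1(Y)$.

Triangulate $Y$ with $S$ and $M$ as subcomplexes. At each vertex off $S$ choose a point in the fibre of the bundle, using the flat sections for vertices on $\partial M$ or in the filling solid torus. These choices mark the lifted vertices off $S$, both in $\widetilde M$ and in $\widetilde Y$. Mark each lifted vertex on $S$ by the corresponding edge of $\T$ or of $\T'$.

Consider a tetrahedron in $M_i$. In either tree, only the vertex corresponding to the piece containing the lifted tetrahedron can contribute to the cocycle. In both cases the contribution is $\Vol$ of the same four points of a fibre. A tetrahedron in the filling solid torus has four equal marks and contributes nothing. By \eqref{Vtree} and Lemma \ref{cocycle},
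$$V(p)=c_\T(M)=c_{\T'}(Y)\leq\vol(Y).\qedhere$$
\end{proof}

\section{Beginning of the proof of Theorem \ref{main}}\label{beginning}

\subsection{Assumptions}

We assume in this section and the next that $\alpha$ and $\beta$ are not boundary slopes and that $\Delta=\Delta(\alpha,\beta)\geq3$. By Proposition \ref{long} we may also assume that
$$\ell(\alpha)\leq8,\qquad\ell(\beta)\leq 8.$$
The notations $A\lesssim B$ and $A=O(B)$ mean that $|A|\leq cB$ for an absolute constant $c$. The following lemma is the only place where $\Delta\geq3$ is needed.

\begin{lemma}\label{delta}
There is a non-zero $\delta\in L$ of the form $a\alpha+b\beta$ with $|a|,|b|\leq\frac9{20}$.
\end{lemma}

\begin{proof}
In the coordinates $(a,b)$ the lattice $L$ has covolume $1/\Delta$. If $\Delta\geq5$ then $(9/10)^2>4/\Delta$, and Minkowski's theorem applies. In general $\beta=j\alpha+\Delta\lambda$, where $\alpha,\lambda$ is a basis of $L$ and $j$ is coprime to $\Delta$. If $\Delta$ is $3$ or $4$ then $j\equiv\pm1\pmod\Delta$, and we take $\delta=(\beta\mp\alpha)/\Delta$.
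\end{proof}

\subsection{The barrier}

We use the subscripts $0,1,2$ for $\delta,\alpha,\beta$ respectively. Put
$$H=\frac{f_0^2}{f_1f_2},\qquad \psi=\log|H|+\frac1{20}\Big(\sqrt{1+x_1^2}+\sqrt{1+x_2^2}\Big),\qquad q=e^{-\psi/8},$$
$$U=V+\kappa\sin\theta_1\tanh x_2 ,$$
where $\kappa$ is as in \eqref{dV}. On the set of bounded points, $U$ is real analytic and $|U-V|\leq1$. On the same set $q$ is a continuous function to $[0,\infty]$, and it vanishes exactly at the poles of $H$.

As $\alpha$ is primitive and $|a|<1$, the class $\delta$ is not parallel to $\alpha$. Therefore $\ell(\delta)\geq1/\ell(\alpha)\geq1/8$. By \eqref{shape}, $|H(p_0)|\geq8^{-8}$, so
\begin{equation}\label{start}
q(p_0)\leq8,\qquad U(p_0)=\vol(M).
\end{equation}

Let $E^\circ$ be the set of bounded points at which $\xi_0,\xi_1,\xi_2$ all differ from $1$. Its complement is finite. On $E^\circ$ define
$$d_i=\min\{1,\operatorname{dist}(u_i,2\pi i\mathbb Z)\},\qquad d=\min\{d_1,d_2\},\qquad r=|x_1|+|x_2| .$$

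\begin{lemma}\label{decay}
On $E^\circ$ we have $d/d_0\lesssim q^2e^{-r/80}$. Moreover $q\to\infty$ at every unbounded point of $E$.
\end{lemma}

\begin{proof}
We have $|f_i|=4\sinh^2(x_i/2)+4\sin^2(\theta_i/2)$, so $\log|f_i|=2\log d_i+|x_i|+O(1)$. Also $2|x_0|=2|ax_1+bx_2|\leq\frac9{10}r$. Hence
$$\psi\leq2\log\frac{d_0^2}{d_1d_2}-\frac r{20}+O(1).$$
Since $d^2\leq d_1d_2$, this gives $(d/d_0)^4\lesssim e^{-\psi}e^{-r/20}$, which is the first claim. At an unbounded point, each of $\xi_1$ and $\xi_2$ has a zero or a pole, by Proposition \ref{killed}(1). So $d=1$ nearby and $r\to\infty$, and the second claim follows from the first.
\end{proof}

\subsection{Estimates for the derivatives}

Let $t$ be a local holomorphic coordinate on $E$. For a function $g$ write $g'=\partial g/\partial t$ and $\mathcal Lg=\partial^2g/\partial t\,\partial\bar t$. Put
$$\zeta_i=u_i',\qquad|\zeta|=|\zeta_1|+|\zeta_2|,\qquad\Lambda=|\zeta|+|\psi'|,\qquad N=\mathcal L\psi+|\psi'|^2 .$$
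Note that $x_i'=\zeta_i/2$, that $\theta_i'=\zeta_i/(2\sqrt{-1})$, and that $\zeta_0=a\zeta_1+b\zeta_2$.

\begin{lemma}\label{direction}
On $E^\circ$ we have $\Lambda^2\lesssim(1+r)^3N$ and
$$d_2|\zeta_1|+d_1|\zeta_2|\lesssim\frac d{d_0}\,\Lambda .$$
\end{lemma}

\begin{proof}
Since $\log|H|$ and the $x_i$ are harmonic,
$$\mathcal L\psi=\frac1{80}\sum_{i=1}^2(1+x_i^2)^{-3/2}|\zeta_i|^2 ,$$
which gives the first inequality. Next,
$$\psi'=\coth(u_0/2)\,\zeta_0-\tfrac12\coth(u_1/2)\,\zeta_1-\tfrac12\coth(u_2/2)\,\zeta_2+O(|\zeta|).$$
The quantity $1+|\coth(u_i/2)|$ is bounded above and below by absolute positive multiples of $1/d_i$. By symmetry we may suppose that $d=d_1$. Solving for the term in $\zeta_1$ gives
$$\frac{|\zeta_1|}{d_1}\lesssim\Big(\frac1{d_0}+\frac1{d_2}\Big)\Lambda .$$
As $d_0,d_2\leq1$, it follows that $d_2|\zeta_1|\lesssim(d_1/d_0)\Lambda$. Finally $d_1|\zeta_2|\leq(d_1/d_0)\Lambda$ trivially.
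\end{proof}

\begin{prop}\label{estimate}
There is an absolute constant $C_1$ such that
$$|\mathcal LU|\leq C_1q^2N,\qquad|U'|^2\leq C_1q^4N$$
at every bounded point where $0<q<\infty$.
\end{prop}

\begin{proof}
Both sides of each inequality are continuous at such points, so it is enough to work on $E^\circ$. By \eqref{dV},
$$V'=\frac{\kappa}{2\sqrt{-1}}(x_1\zeta_2-x_2\zeta_1),\qquad\mathcal LV=\frac\kappa2\operatorname{Im}(\bar\zeta_1\zeta_2).$$
We have $|x_i|\leq(1+r)d_i$, $|\sin\theta_1|\leq d_1$ and $|\tanh x_2|\leq d_2$. Therefore
$$|U'|\lesssim(1+r)(d_2|\zeta_1|+d_1|\zeta_2|).$$
Differentiating the correction term twice, and using $|\tanh''|\leq2|\tanh|$, we find
$$\mathcal LU=\frac\kappa2\big(1-\cos\theta_1\operatorname{sech}^2x_2\big)\operatorname{Im}(\bar\zeta_1\zeta_2)+O(d_1d_2|\zeta|^2).$$
The factor in parentheses is $O(d_1+d_2)$. (This cancellation is the purpose of the correction term.) Thus
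$$|\mathcal LU|\lesssim(d_2|\zeta_1|+d_1|\zeta_2|)\,|\zeta|+d\,|\zeta|^2 .$$
Lemmas \ref{direction} and \ref{decay} now give
$$|\mathcal LU|\lesssim\frac d{d_0}\Lambda^2\lesssim(1+r)^3e^{-r/80}q^2N$$
and
$$|U'|^2\lesssim(1+r)^2\frac{d^2}{d_0^2}\Lambda^2\lesssim(1+r)^5e^{-r/40}q^4N .$$
The factors involving $r$ are bounded by absolute constants.
\end{proof}

\section{End of the proof of Theorem \ref{main}}\label{end}

Fix an absolute constant $k\geq1$ such that
\begin{equation}\label{k}
\frac{128\cdot10^2\,C_1}{k^2}\leq\frac12,\qquad\frac{7k}{128}\geq10\,C_1 ,
\end{equation}
and put $G=U-kq$. By Lemma \ref{decay}, setting $G=-\infty$ at the unbounded points makes $G$ a continuous function from $E$ to $[-\infty,\infty)$. Let $p$ be a point where it takes its maximum. Since $G(p)\geq G(p_0)>-\infty$, the point $p$ is bounded.

\begin{lemma}\label{maximum}
The function $H$ has a pole at $p$.
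\end{lemma}

\begin{proof}
From $G(p)\geq G(p_0)$, \eqref{vmax} and \eqref{start} we get
$$kq(p)\leq U(p)-U(p_0)+kq(p_0)\leq1+8k ,$$
so $q(p)\leq9$. Suppose that $q(p)>0$. Choose a coordinate disc about $p$, consisting of bounded points, on which $q(p)/2\leq q\leq10$. There
$$G'=U'+\frac{kq}8\psi',\qquad\mathcal LG=\mathcal LU+\frac{kq}8\Big(\mathcal L\psi-\frac18|\psi'|^2\Big)=\mathcal LU+\frac{kq}8\Big(N-\frac98|\psi'|^2\Big).$$
The first equation, Proposition \ref{estimate} and \eqref{k} give
$$|\psi'|^2\leq\frac{128}{k^2q^2}\big(|G'|^2+|U'|^2\big)\leq\frac{128}{k^2q^2}|G'|^2+\frac N2 .$$
Substituting this in the second, and using Proposition \ref{estimate} and \eqref{k} again, we obtain
$$\mathcal LG\geq\Big(\frac{7k}{128}-C_1q\Big)qN-\frac{18}{kq}|G'|^2\geq-A|G'|^2,\qquad A=\frac{36}{kq(p)} .$$
Hence $\mathcal L(e^{AG})=Ae^{AG}(\mathcal LG+A|G'|^2)\geq0$. So $e^{AG}$ is subharmonic on the disc and has a maximum at its centre, and therefore $G$ is constant near $p$.

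Now $G$ is real analytic on the set of bounded points where $0<q<\infty$. This set is connected, because its complement in $E$ is finite. So $G$ is constant on it. This is impossible, since $G$ tends to $-\infty$ at the unbounded points. Thus $q(p)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We have $\ord_pf_\gamma=2n_p(\gamma)$. So Lemma \ref{maximum} says that $n_p(\alpha)+n_p(\beta)>2n_p(\delta)$, and one of $n_p(\alpha)$, $n_p(\beta)$ exceeds $n_p(\delta)$. By Proposition \ref{killed}(2),
$$V(p)\leq\max\{\vol(M(\alpha)),\vol(M(\beta))\}.$$
On the other hand, by \eqref{start} and the fact that $q(p)=0$,
$$\vol(M)-8k\leq G(p_0)\leq G(p)=U(p)\leq V(p)+1 .$$
The theorem follows with $C=8k+1$. This constant also covers the case of a long slope, which was disposed of by Proposition \ref{long}.
\end{proof}

\section{Proof of Corollary \ref{four} and Theorems \ref{nonhaken} and \ref{seifert}}\label{applications}

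\begin{proof}[Proof of Corollary \ref{four}]
By Theorem \ref{main}, two distinct slopes of the kind described are at distance $1$ or $2$. They therefore have distinct images in the projective line of $H_1(T;\mathbb Z/3)$, which has four points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nonhaken}]
We use \cite[Theorem 2.0.3]{CGLS}. It says that if $M$ is a hyperbolic knot manifold with first Betti number $1$ and $\alpha$ is a boundary slope, then one of the following holds:
\begin{itemize}
\item $M(\alpha)$ is Haken;
\item $M(\alpha)$ is a connected sum of two lens spaces;
\item $M$ contains a closed essential surface which remains incompressible in $M(\gamma)$ whenever $\Delta(\alpha,\gamma)>1$;
\item $M$ fibres over the circle with planar fibre of boundary slope $\alpha$, so that $M(\alpha)\cong S^1\times S^2$.
\end{itemize}
In case (1), $M(\alpha)$ has finite first homology, so $M$ has first Betti number $1$. None of the four alternatives can hold for $\alpha$ or for $\beta$. So neither is a boundary slope, and Theorem \ref{main} applies.

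In case (2), the meridian is at distance $|q|\geq3$ from $p/q$ and gives a filling of volume zero. Under the first hypothesis, apply part (1). Under the second, the list shows that the meridian is not a boundary slope, and we apply Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{seifert}]
A small Seifert manifold with finite first homology is irreducible and non-Haken, and has volume zero. So (1) follows from Theorem \ref{nonhaken}(1).

For (2), suppose that there are infinitely many distinct manifolds $X_n$, with slopes $\alpha_n,\beta_n$ of the given kind at distance at least $4$, none of which is a filling of one of the four listed manifolds. Their volumes are bounded by (1). By the theorem of J{\o}rgensen and Thurston \cite[Chapters 5 and 6]{Th}, after passing to a subsequence there is a hyperbolic manifold $X$ with at least two cusps such that $X_n$ is obtained by filling all the cusps of $X$ but one, along slopes tending to infinity. Moreover, the cusp shapes of the $X_n$ converge to that of the remaining cusp of $X$.

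The slopes $\alpha_n$ and $\beta_n$ have normalised length at most $7.5832$, since longer slopes give hyperbolic fillings \cite{HK}. Passing to a further subsequence, we may assume that they are fixed slopes $\alpha,\beta$ on $\partial X$. If $X(\alpha)$ were hyperbolic, then so would be $X_n(\alpha)$ for large $n$, and similarly for $\beta$. So by Thurston's hyperbolisation theorem, each of $X(\alpha)$ and $X(\beta)$ contains an essential sphere, disc, annulus or torus.

If either contains an essential sphere or disc, then $\Delta(\alpha,\beta)\leq3$; see the table in \cite{Go3}. Otherwise, if either contains an essential annulus, then $X$ is $M_1$, $M_2$ or $M_3$ by \cite{GW1} and \cite{GW2}. In the remaining case both are toroidal. Since $X$ has more than one cusp, it is then one of $M_1,M_2,M_3,M_{14}$ by \cite{Go1} and \cite{GW3}. In each case we have a contradiction.
\end{proof}

\end{document}
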